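\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill{\rule{5pt}{5pt}}\par\medskip}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lda}{\lambda}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
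\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\WW}{\mathbb W}
\newcommand{\HH}{\mathsf H}
\newcommand{\qb}[2]{[\![#1,#2]\!]}
\newcommand{\no}[1]{{:}#1{:}}
\begin{document}

\begin{center}
{\Large\bf On the quantization of dual Lax pairs and the\\[2mm]
Feigin--Frenkel conjecture for AKNS hierarchies}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}
\centerline{\bf Abstract}
\medskip

Any time $t_k$ of the AKNS hierarchy can serve as the space variable, and each choice gives a Hamiltonian field theory with its own phase space. We prove, for every simple Lie algebra $\g$, that all these dual theories remain integrable when quantized in a vertex algebra: (i) For quantizations that respect space-time reversal, the obstruction to commuting quantum Hamiltonians lies in one cohomology group, which depends neither on the space variable nor on the Poisson bracket; (ii) This group is zero; (iii) Hence all local Hamiltonians have commuting quantum lifts, both for the ultralocal $r$-matrix bracket and for the second, non-ultralocal bracket. For $k=1$ and the second bracket this proves the conjecture of Feigin and Frenkel on the local Hamiltonians of the quantum $\g$-AKNS hierarchy. It also gives ${\rm rank}\,\g$ commuting conserved charges of every spin for the homogeneous sine-Gordon perturbation of the universal parafermion algebra. Quantum corrections are computed for the nonlinear Schr\"odinger and Gerdjikov--Ivanov hierarchies.

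\section{Introduction}

This paper is about what becomes of space-time duality when the Ablowitz--Kaup--Newell--Segur (AKNS) hierarchy is quantized. In the formulation of Flaschka, Newell and Ratiu (FNR) \cite{FNR}, the hierarchy is a family of commuting flows, none of which is singled out as translation in space. Following observations in \cite{CK,ACDK}, Avan and Caudrelier \cite{AC} proved for ${\rm sl}(2,\CC)$ that taking any time $t_k$ as the space variable gives a field theory whose Lax matrix obeys Sklyanin's ultralocal bracket, with an $r$-matrix independent of $k$. One PDE thus has several ``dual'' Hamiltonian formulations. The covariant theory that grew out of this result \cite{CS1,CS2,CSV} is classical. But each dual bracket leads to its own algebra of quantum fields, and one would like to know whether these quantum theories are integrable.

We understand quantization in the sense of conformal field theory. The fields generate a vertex algebra, and one looks for normally ordered densities whose integrals commute. Normal ordering alone does not achieve this, and the problem is nontrivial already for $k=1$. There the second Poisson bracket is quantized by the affine Kac--Moody algebra. Feigin and Frenkel conjectured that all local Hamiltonians of the $\g$-AKNS hierarchy can be quantized, giving ${\rm rank}\,\g$ commuting charges of each positive spin. We refer to the statement in \cite[Section 3]{FF07}, which goes back to Conjecture 1 of \cite{FF99}.\footnote{The introduction of \cite{FF07} lists this existence as established in \cite{FF99}. However, \cite{FF99} proves its conjecture in the classical limit, and the body of \cite{FF07} treats the quantum statement as a conjecture.}

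We solve the problem for all simple $\g$, all $k$ and both brackets. The proof has three steps.

{\bf Step 1} (Section \ref{s:coh}) {\bf The cohomology of the flows}

Let $\fa$ be the abelian Lie algebra of the flows and $\cB$ the algebra of neutral local fields. We show that space-time reversal acts on $\HH^j(\fa,\cB)$ by $(-1)^j$ for $j\le3$ (Theorem \ref{th:coh}). No space variable and no Poisson bracket enter this statement.

{\bf Step 2} (Section \ref{s:quant}) {\bf Quantization of the dual brackets}

We choose a space variable and any quantization that respects the reversal. The leading term in the commutator of two quantum Hamiltonians defines a cohomology class whose parity is forbidden by Step 1, so it can be removed (Theorem \ref{th:main}). We then construct such quantizations for both brackets and every $k$ (Theorem \ref{th:dual}).

{\bf Step 3} (Section \ref{s:FF}) {\bf Finite level}

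For the current algebra, Step 2 gives formal series in the inverse level. We characterize the Hamiltonians by a linear equation, namely conservation in the homogeneous sine-Gordon model. This makes them polynomial in the inverse level and proves the conjecture at every nonzero level (Theorem \ref{th:FF}).

The diagram shows how Steps 1 and 2 treat two dual formulations at once.
\[
\begin{array}{ccccc}
\text{bracket with }x=t_n&\longleftarrow&\text{FNR flows on }\cB&\longrightarrow&\text{bracket with }x=t_k\\
\downarrow&&\downarrow&&\downarrow\\
\text{quantum anomaly}&\longrightarrow&\framebox{$\HH^3(\fa,\cB)^{\rm even}=0$}&\longleftarrow&\text{quantum anomaly}
\end{array}
\]
Section \ref{s:cl} contains the classical material and Section \ref{s:ex} the examples. We finish this introduction by placing the results in the literature.

$\bullet$ For the KdV hierarchies, quantum Hamiltonians were constructed by Feigin and Frenkel \cite{FF96} from a complex of screening operators; see \cite{Zh} for a recent explicit construction. For the $\g$-AKNS hierarchy, Fern\'andez-Pousa, Gallas, Hollowood and Miramontes \cite{FGHM} found the quantum densities of conformal weights $2$ and $3$. The case $\g={\rm sl}(2,\CC)$, $k=1$ is special because of its relation to $W_\infty$-algebras, and has long been studied (see e.g. \cite{FW}). We know of no earlier construction in all spins for general $\g$, and of none for the ultralocal dual brackets with $k\ge2$. The charges conjectured in \cite{LVY} for affine Gaudin models are a different family, labelled by exponents.

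$\bullet$ Several ideas are borrowed. The phase space as a homogeneous space, the use of the Bernstein--Gelfand--Gelfand resolution and the exclusion of obstructions by parity come from \cite{FF96,FF99}. We apply them to the complex of the flows, and we need no quantum group. That this complex governs quantization was shown in finite dimension by Garay and van Straten \cite{GvS}. It was studied for affine Jacobians in \cite{NS}, and for KdV, by a filtration with Koszul quotients, in \cite{Ya}. Lemma \ref{l:fact} is modelled on Teleman's factorization theorem \cite{Te}. The main new ingredient is Lemma \ref{l:triv}.

\section{Algebraic construction of the dual hierarchies}\label{s:cl}

The results of this section are essentially known \cite{FNR,DS,RSTS,BGHM,AC}. We prove them in the form that we need.

Let $\g=\h\oplus\m$ be a complex simple Lie algebra of rank $\ell$, where $\h$ is a Cartan subalgebra and $\m$ is the sum of the root spaces. The invariant form $(~,~)$ gives long roots squared length $2$, and $h^\vee$ is the dual Coxeter number. Let $\theta$ be a Chevalley involution, so that $\theta=-1$ on $\h$, and write $x^t=-\theta x$. We set
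\be
\cL=\g[\lda,\lda^{-1}],\quad \p=\g[\lda],\quad \cL_-=\lda^{-1}\g[\lda^{-1}],\quad
\ft=\h[\lda,\lda^{-1}],\quad \fa=\lda\h[\lda].
\ee
For Laurent series in $\lda^{-1}$, $X_+$ is the polynomial part, $X_-=X-X_+$, and $\langle X,Y\rangle$ is the coefficient of $\lda^{-1}$ in $(X,Y)$.

Let $K\supset T$ be the groups with Lie algebras $\lda^{-1}\g[[\lda^{-1}]]\supset\lda^{-1}\h[[\lda^{-1}]]$. Each point of $K/T$ has a unique representative
\be
\label{phi}
\phi=\exp\sum_{j\ge1}u_j\lda^{-j},\qquad u_j\in\m .
\ee
Let $\cA$ be the algebra of polynomials in the components of the $u_j$. We give $u_j$ {\it weight} $j$ and $\lda$ weight $1$. For $a\in\ft$ put $Q_a=\phi a\phi^{-1}$ and $V_a=(Q_a)_+$. The FNR flows are the derivations $\partial_a$ of $\cA$, $a\in\h[\lda]$, induced by the vector fields $-(Q_a)_-\phi$ on $K$. They commute, and
\be
\label{FNR}
\partial_aQ_b=[V_a,Q_b],\qquad \partial_aV_b-\partial_bV_a=[V_a,V_b].
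\ee
Expanding $Q_a$ to first order gives
\be
\label{lin}
\partial_{h\lda^n}u_j=[h,u_{j+n}]+\text{nonlinear terms},\qquad h\in\h .
\ee
Eigenvalues of $\h$ will be called {\it charges}. The subalgebra of $\cA$ of charge zero is $\cB=\CC\oplus\cB_+$, where $\cB_+$ is the part of positive weight.

The map $\phi\mapsto\theta(\phi)$ induces an involution of $\cA$ and of $\cB$, again denoted $\theta$. It replaces each $V_a$ by $V_a^t$ and it reverses all the times: $\theta\partial_a=-\partial_a\theta$.

We now choose a space variable. Fix a regular element $A\in\h$ and an integer $k\ge1$, and put
\be
s=A\lda^k,\qquad \partial=\partial_s,\qquad V=V_s,\qquad \cF=\cB/\partial\cB .
\ee
The class of $f$ in $\cF$ is written $\int f$. For $A=\sigma_3$, $V$ is the Lax matrix $V_k^{(k)}$ of \cite{AC}. The pairing $\langle~,~\rangle$ makes $\p$ the dual of the Lie algebra of $K$, and $V$ runs through the coadjoint orbit $\cO_k$ of $A\lda^k$. Since $A$ is regular, $u_1,\dots,u_k$ are global coordinates on $\cO_k$. By \eqref{lin} and induction on the weight, $\cA$ is freely generated by the components of $\partial^nu_j$ with $j\le k$, $n\ge0$. So $\cA$ is the algebra of differential polynomials on $\cO_k$.

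The {\it first bracket} is the ultralocal extension of the Lie--Poisson bracket of $\cO_k$. With $\Pi\in\g\otimes\g$ the Casimir tensor, it reads
\be
\label{Skl}
\{V_1(\lda,x),V_2(\mu,y)\}=\delta(x-y)\Big[\frac{\Pi}{\lda-\mu},V_1(\lda,x)+V_2(\mu,y)\Big].
\ee

\begin{proposition}\label{p:first}
The series $Z=\phi^{-1}V\phi-\phi^{-1}\partial\phi$ has coefficients in $\h\otimes\cB$. The functionals
\be
H_a=\int\langle a,Z\rangle,\qquad a\in\h[\lda],
\ee
are $\theta$-invariant and satisfy $\partial_aH_b=0$. For the first bracket, $H_a$ generates $\partial_a$.
\end{proposition}
\prf
Put $Z_a=\phi^{-1}V_a\phi-\phi^{-1}\partial_a\phi$. The first equation in \eqref{FNR} says that $Z_a$ commutes with $\h$. The second then gives $\partial_aZ=\partial Z_a$. Hence $\partial_aH_b=0$, and $Z$ has charge zero because $Z_h=h$. The involution replaces $Z$ by $Z^t=Z$.

For any variation, $\psi=\phi^{-1}\delta\phi$ satisfies $\delta Z=\phi^{-1}\delta V\phi-\partial\psi+[Z,\psi]$. The last term is orthogonal to $\h$, so
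\be
\label{var}
\delta\int\langle a,Z\rangle=\int\langle Q_a,\delta V\rangle,\qquad a\in\ft .
\ee
The gradient of $H_a$ is therefore $(Q_a)_-$, and $\{H_a,V\}=[V,(Q_a)_-]_+=[Q_s,(Q_a)_-]_+=\partial_aV$.
\finprf

For the second bracket we start from a larger phase space. Let $\cV$ be the algebra of differential polynomials in $U\in\cO_{k-1}$ and $J\in\g$, where $\cO_0=\{A\}$. The field $U$ has the bracket \eqref{Skl}. It commutes with $J$, which has the current algebra bracket
\be
\label{KM}
\{F,J\}=\partial\xi+[J,\xi],\qquad \xi=\delta F/\delta J .
\ee
Put $V=\lda U-J$. Since ${\rm ad}\,A$ is invertible on $\m$, there is a unique series \eqref{phi} with coefficients in $\cV$ for which $Z=\phi^{-1}V\phi-\phi^{-1}\partial\phi$ is $\h$-valued. Its coefficients $u_1,\dots,u_{k-1}$ are the coordinates of $U$. Hence
\be
Z=A\lda^k-I+O(\lda^{-1}),\qquad I=J_\h+\nu(U),
\ee
where $\nu:\cO_{k-1}\to\h$ is homogeneous of weight $k$. Let $(I)$ be the differential ideal generated by $I$.

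\begin{proposition}\label{p:second}
One has $\cV/(I)=\cA$. The function $-(h,\nu)$ is the Hamiltonian of the vector field $[h,U]$ on $\cO_{k-1}$. For $a\in\fa$, the density of
\be
G_a=\int\langle\lda^{-1}a,Z\rangle
\ee
Poisson commutes with $I$, and $G_a$ generates $\partial_a$ on $\cV/(I)$.
\end{proposition}
\prf
The polynomial part of $V=\phi Z\phi^{-1}+\partial\phi\,\phi^{-1}$ is $V=V_s-I$. So $\partial=\partial_s$ modulo $(I)$, and both $\cV/(I)$ and $\cA$ are the free differential algebra on $u_1,\dots,u_k$. Formula \eqref{var} still holds and gives
\be
\label{gradG}
\delta G_a=\int\Big(\langle Q_a,\delta U\rangle-(V_a(0),\delta J)\Big),\qquad a\in\h[\lda],
\ee
where $V_a(0)$ is the value at $\lda=0$. Modulo $(I)$ we have $U=V_{A\lda^{k-1}}$ and $J=-V_s(0)$. The flow of $U$ is then $\partial_aU$ as in the previous proof. The flow of $J$ is $\partial_aJ$ by \eqref{KM} and the zero curvature equation at $\lda=0$.

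Taking $a=h$ in \eqref{gradG} proves the claim on $\nu$. It follows that $I$ generates the gauge transformations $\delta V=\partial\epsilon+[\epsilon,V]$, with $\epsilon(x)\in\h$. By uniqueness of $\phi$ they act by $\delta Z=\partial\epsilon$, so they fix the coefficients of negative powers of $\lda$ in $Z$.
\finprf

The fields $I$ form a nondegenerate Heisenberg algebra. We recall in \eqref{SvN} below that its Poisson commutant in $\cV$ maps isomorphically onto $\cB\subset\cV/(I)$. This defines the {\it second bracket} on $\cB$. Its Hamiltonians are $G_a=H_{a/\lda}$.

\begin{lemma}\label{l:Darboux}
The orbit $\cO_k$ has homogeneous polynomial coordinates in which the Poisson bracket is constant and $\h$ and $\theta$ act linearly. The involution $\theta$ changes the sign of the bracket.
\end{lemma}
\prf
The last claim holds because transposition reverses commutators. In the coordinates $u_1,\dots,u_k$ the actions are linear, and the symplectic form $\Omega$ is polynomial of weight $k+1$. Write $\Omega=\Omega_0+\Omega_n+\dots$ according to the degree of the coefficients, with $n\ge1$. Contraction with the Euler field gives a primitive $\beta$ of $\Omega_n$ with the same weight and symmetries. Define a vector field $v$ by $\iota_v\Omega_0=-\beta$. It commutes with $\h$ and $\theta$, preserves the weight and raises the degree. So $\exp v$ is a polynomial automorphism, and it removes $\Omega_n$. The process ends because the degree is bounded by the weight.
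\finprf

\section{From classical to quantum: transfer of the commuting Hamiltonians}

\subsection{The cohomology of the FNR flows}\label{s:coh}

No space variable is used in this subsection. All modules are graded by weight, $N^\vee$ denotes the graded dual of $N$, and cochains are finite sums of homogeneous multilinear maps. A cochain has weight $w$ if it raises weights by $w$; we indicate this by a subscript. The involution $\theta$ acts on both the arguments and the values of a cochain. ``Even'' and ``odd'' refer to this action.

Let $M$ be a finite-dimensional $\g$-module, regarded as a $\p$-module by evaluation at $\lda=0$. By \eqref{FNR}, the operators
\be
\nabla_a=\partial_a-V_a(0)
\ee
define an action of $\h[\lda]$ on $\cA\otimes M$. Let $\cB(M)$ be the part of charge zero, so that $\cB(\CC)=\cB$. The other charges do not contribute to cohomology, hence
\be
\label{XM}
X^\bullet(M):=\HH^\bullet(\h[\lda],\cA\otimes M)=\Lambda^\bullet\h^*\otimes\HH^\bullet(\fa,\cB(M)).
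\ee
We first rewrite this as a cohomology of $\p$. Let $N=U(\cL)\otimes_{U(\ft)}\CC$.

\begin{lemma}\label{l:Shapiro}
There is a natural isomorphism $X^\bullet(M)\cong\HH^\bullet(\p,M\otimes N^\vee)$. For $M=\CC$ it commutes with $\theta$.
\end{lemma}
\prf
The graded $\cL$-module $\widetilde M$ coinduced from the $\p$-module $M$ is the space of polynomial maps $f:K\to M$, with the action
\[
(x\cdot f)(\phi)=(\phi x\phi^{-1})_+\cdot f(\phi)+\frac{d}{d\epsilon}f\big(e^{\epsilon(\phi x\phi^{-1})_-}\phi\big)\Big|_{\epsilon=0}.
\]
It is cofree over $\ft\cap\cL_-$, with invariants $\cA\otimes M$. On these, $a\in\h[\lda]$ acts by $-\nabla_a$. The Hochschild--Serre spectral sequence gives $X^\bullet(M)=\HH^\bullet(\ft,\widetilde M)$. By Shapiro's lemma, used twice, this equals ${\rm Ext}^\bullet_\cL(N,\widetilde M)={\rm Ext}^\bullet_\p(N,M)$.
\finprf

The next lemma is the main point. Informally, it says that a resonance among linear waves with nonzero spectral parameters must have total charge zero. Put $\p_m=\lda^m\p$.

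\begin{lemma}\label{l:triv}
For all $q\ge0$ and $m\ge1$ there is $m'\ge m$ such that $\p$ acts trivially on the image of
\be
\label{trans}
\HH_q(\p_{m'},N)\longrightarrow\HH_q(\p_m,N).
\ee
\end{lemma}
\prf
The $\p_m$ are ideals of $\p$, so \eqref{trans} is a map of $\p$-modules, on which $\h$ acts semisimply. The ideal of $\p$ generated by $\h$ is $\p$ itself. It is therefore enough to find $m'$ such that \eqref{trans} kills all components of nonzero charge.

Filter the chain complex $\Lambda^\bullet\p_m\otimes N$ by the total number $n$ of factors from $\m[\lda,\lda^{-1}]$. This filtration is increasing and exhaustive, and it starts at $n=0$. Passing to the associated graded replaces the bracket $[\m,\m]$ by zero. By the Poincar\'e--Birkhoff--Witt theorem, we obtain the chain complex of $\lda^m\h[\lda]\ltimes\lda^m\m[\lda]$ with coefficients in the symmetric algebra $S(\m[\lda,\lda^{-1}])$. This module is free over the abelian ideal $\lda^m\m[\lda]$. So the $n$-th graded piece has homology
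\be
\label{gr}
\HH_q\big(\lda^m\h[\lda],S^n(\m\otimes D_m)\big),\qquad D_m=\CC[\lda,\lda^{-1}]/\lda^m\CC[\lda],
\ee
naturally in $m$.

The symmetric power is a direct summand of the tensor power. The latter is a sum of copies of $D_m^{\otimes n}$, one for each sequence of roots $(\alpha_1,\dots,\alpha_n)$. Such a copy has charge $\sum\alpha_i$. It is a module over $\CC[x]=\CC[x_1,\dots,x_n]$, where $x_i$ multiplies the $i$-th factor by $\lda$. Up to a shift of weight, it is the graded dual of $\CC[x]$. The element $h\lda^j$ acts on it by
\be
f_{h,j}=\sum_{i=1}^n\alpha_i(h)\,x_i^j .
\ee
The homology of this copy is thus the Koszul homology of the polynomials $f_{h,j}$, $j\ge m$. Let $\mathfrak i$ be the ideal they generate and $\Sigma\subset\CC^n$ its zero set. By Vandermonde's determinant, every point of $\Sigma$ satisfies
\be
\label{res}
\sum_{i:\,x_i=c}\alpha_i=0\qquad\text{for each }c\neq0 .
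\ee
This has two consequences.

(a) A nonzero value $c$ cannot be taken by exactly one coordinate. Hence $\Sigma$ has codimension at least $n/2$. For a finite subfamily of the $f_{h,j}$ generating $\mathfrak i$, the $q$-th Koszul homology of $\CC[x]^\vee$ is dual to the $q$-th Koszul cohomology of $\CC[x]$. This vanishes for $q<{\rm codim}\,\Sigma$ \cite[Chapters 17, 18]{Ei}. Taking the direct limit over subfamilies, \eqref{gr} vanishes for $n>2q$, whatever $m$ is.

(b) If $\sum\alpha_i\ne0$, then $x_1\cdots x_n$ vanishes on $\Sigma$. Some power of it lies in $\mathfrak i$ and so annihilates the Koszul homology. Now the transition map factors through
\[
\HH_q(\lda^m\h[\lda],D_{m'}^{\otimes n})\longrightarrow\HH_q(\lda^m\h[\lda],D_m^{\otimes n}).
\]
If we identify $D_m$ with $D_{m'}$ by multiplication by $\lda^{m'-m}$, this map becomes multiplication by $(x_1\cdots x_n)^{m'-m}$. It is zero for large $m'$.

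By (a), only finitely many sequences of roots matter, and the filtration of $\HH_q(\p_m,N)$ has nonzero quotients only for $0\le n\le2q$. These quotients are natural subquotients of \eqref{gr}. By (b), for each $m$ there is $m'$ such that \eqref{trans} strictly lowers the filtration on the components of nonzero charge. A composite of $2q+1$ such maps kills them.
\finprf

We recall the theorems of Garland and Lepowsky for $\cL=\cL_-\oplus\p$.

\begin{proposition}\label{p:GL}\cite{GL}
Let $M_p=\HH_p(\cL_-)$, a finite-dimensional graded $\g$-module.
\begin{enumerate}
\item No irreducible $\g$-module occurs twice in $\bigoplus_pM_p$, and $\HH^p(\p_1)\cong M_p\cong M_p^*$ as $\g$-modules. One has $M_0=\CC$ and $M_1=\g$. The module $M_2$ is irreducible, except for $\g={\rm sl}(n,\CC)$ with $n\ge3$, where it is the sum of two mutually dual irreducible modules of the same weight.
\item The trivial $\cL$-module has a graded resolution $P_\bullet\to\CC$ in which $P_p$ has a finite filtration with quotients $U(\cL)\otimes_{U(\p)}M$, one for each irreducible summand $M$ of $M_p$.
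\end{enumerate}
\end{proposition}
The resolution is the generalized kernel of the affine Casimir operator in the standard complex $U(\cL)\otimes_{U(\p)}\Lambda^\bullet(\cL/\p)$, so $\theta$ acts on it. For $p\le2$, $M_p$ has a single weight, so $P_p=U(\cL)\otimes_{U(\p)}M_p$.

Put $\Gamma^\bullet(M)=\HH^\bullet(\p,\g;M)=(\HH^\bullet(\p_1)\otimes M)^\g$. This space is finite-dimensional. For an irreducible summand $M$ of $M_p^*$ it is a line in degree $p$. Since $\g$ is semisimple,
\be
\label{HS}
\HH^\bullet(\p,M)=\Gamma^\bullet(M)\otimes\HH^\bullet(\g)=\Gamma^\bullet(M)\otimes\HH^\bullet(\p).
\ee
Write $X^\bullet=X^\bullet(\CC)$.

\begin{lemma}\label{l:fact}
The cup product $\Gamma^\bullet(M)\otimes X^\bullet\to X^\bullet(M)$ is an isomorphism.
\end{lemma}
\prf
We use Lemma \ref{l:Shapiro}. The Hochschild--Serre spectral sequences of the ideals $\p_m$ form a direct system of first quadrant spectral sequences, all converging to $X^\bullet(M)$. By the dual of Lemma \ref{l:triv}, $\p$ acts trivially on $\Xi^q=\varinjlim_m\HH^q(\p_m,N^\vee)$. So the limit spectral sequence has
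\[
E_2^{p,q}=\varinjlim_m\HH^p\big(\p/\p_m,M\otimes\HH^q(\p_m,N^\vee)\big)=\HH^p(\p,M)\otimes\Xi^q .
\]
Choose homogeneous cocycles representing a basis of $\Gamma^\bullet(M)$. They factor through $\p/\p_m$ for large $m$. Cup product with them maps the spectral sequence for $\CC$, tensored with $\Gamma^\bullet(M)$, to the one for $M$. By \eqref{HS} this is an isomorphism on $E_2$, hence on the abutment.
\finprf

We can now prove the main result of this subsection.

\begin{theorem}\label{th:coh}
\begin{enumerate}
\item[]
\item For $j\le3$, $\theta$ acts on $\HH^j(\fa,\cB)$ by $(-1)^j$.
\item $\HH^0(\fa,\cB)=\CC$, and $\dim\HH^1(\fa,\cB)_w=\ell$ for all $w\ne0$.
\item $\HH^1(\fa,\cB(\g))_0=0$ and $\HH^2(\fa,\cB(\g))_{-1}=0$.
\end{enumerate}
\end{theorem}
\prf
By Shapiro's lemma, $Y^j:=\HH^j(\cL,N^\vee)=\HH^j(\ft)$ is the space of alternating $j$-forms on $\ft$, on which $\theta$ acts by $(-1)^j$. Let $\omega(x,y)=\langle\partial_\lda x,y\rangle$ be the Kac--Moody cocycle of $\cL$. Its restriction to $\ft$ has infinite rank. On a finite-dimensional space, multiplication by a $2$-form of rank greater than $2j$ is injective on $j$-forms. Restricting to large finite-dimensional subspaces of $\ft$, we see that
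\be
\label{Lef}
\omega\wedge{}:Y^j\to Y^{j+2}\quad\text{is injective.}
\ee

The resolution $P_\bullet$ gives a $\theta$-equivariant spectral sequence
\[
E_1^{p,q}={\rm Ext}^q_\cL(P_p,N^\vee)\ \Longrightarrow\ Y^{p+q}.
\]
Let $F^\bullet$ be the filtration of $Y$. By Shapiro's lemma and Lemma \ref{l:fact},
\be
\label{E1}
E_1^{p,q}=0\ \ (q<p),\qquad E_1^{0,q}=X^q,\qquad E_1^{1,q}=\Gamma^1(M_1^*)\otimes X^{q-1},\qquad
E_1^{2,2}=\Gamma^2(M_2^*)\otimes X^0 .
\ee
In particular $X^0=Y^0=\CC$, $F^1Y^1=0$, $F^2Y^n=0$ for $n\le3$, and $F^2Y^4=E_\infty^{2,2}$. We denote the edge map $Y^j\to X^j$ by $\xi\mapsto\bar\xi$.

Consider the same spectral sequence with coefficients in $\CC$. The class $\omega\in\HH^2(\cL)$ is nonzero and vanishes on $\p$. So it lies in $F^1$, and its leading term is a generator $\gamma$ of the line $\Gamma^1(M_1^*)$. Cup product with a cocycle representing $\xi\in Y^j$ maps this spectral sequence to ours, and acts on $E_1$ by multiplication by $\bar\xi$. Therefore
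\be
\label{mult}
\omega\wedge\xi\in F^1Y^{j+2},\quad\text{with leading term }\gamma\otimes\bar\xi .
\ee
Taking $\xi=1$ gives $\bar\omega=0$. Taking $\xi=\omega$ then gives $0\ne\omega\wedge\omega\in F^2Y^4$.

The space $E_1^{2,2}$ is either a line or a sum of two lines. In the second case $\theta$ exchanges them, because twisting a $\g$-module by $\theta$ gives its dual. So the even part of $E_1^{2,2}$ has dimension at most one. Since $Y^4$ is even, we conclude that
\be
\label{F2}
F^2Y^4=\CC\,\omega\wedge\omega,\quad\text{and the even part of $E_1^{2,2}$ survives to $E_\infty$.}
\ee

We show by induction that $d_1$ vanishes on $X^j$ for $j=1,2,3$. Suppose that $Y^{j-1}\to X^{j-1}$ is onto, and let $x\in X^j$. Then $d_1x=\gamma\otimes\bar\xi$ for some $\xi\in Y^{j-1}$, and $\omega\wedge\xi\in F^2Y^{j+1}$ by \eqref{mult}. For $j\le2$, \eqref{Lef} gives $\xi=0$. For $j=3$, \eqref{Lef} and \eqref{F2} give $\xi\in\CC\omega$. In all cases $\bar\xi=0$, so $d_1x=0$. For $j\le2$ the higher differentials vanish on $X^j$ by \eqref{E1}. So $Y^j\to X^j$ is onto, and the induction continues.

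On $X^3$ there remains only $d_2$, with values in $E_2^{2,2}$. By \eqref{F2} it vanishes on the even part of $X^3$. That part is therefore a quotient of the even part of $Y^3$, which is zero. We have shown that $\theta$ acts on $X^j$ by $(-1)^j$ for $j\le3$, and that $X^1=Y^1=\ft^\vee$. With \eqref{XM}, this proves 1 and 2.

Finally, $\Gamma^\bullet(\g)$ is a line of degree $1$ and weight $-1$, so $X^j(\g)_w=X^{j-1}_{w+1}$ by Lemma \ref{l:fact}. Hence $\HH^0(\fa,\cB(\g))=0$, and $\HH^1(\fa,\cB(\g))$ is a line of weight $-1$. The space $X^2(\g)_{-1}=X^1_0$ has dimension $\ell$. It is therefore exhausted by the summand $\h^*\otimes\HH^1(\fa,\cB(\g))$ of \eqref{XM}. This proves 3.
\finprf

\subsection{Absence of anomalies and quantization of the dual brackets}\label{s:quant}

Fix again $s=A\lda^k$. We use the standard notation $f_{(n)}g$ for the products of a vertex algebra \cite{Kac}. Let $R$ be either $\CC[\hbar]$, with $\hbar$ of positive weight, or $\CC[[\hbar]]$, with $\hbar$ of weight zero.

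\begin{definition}\label{d:rev}
A reversible quantization of $(\cB,\partial)$ is a vertex algebra $\BB$ over $R$ with the following properties.
\begin{enumerate}
\item $\BB\cong R\otimes\cB$ as a graded $R$-module, and the $n$-th product lowers the total weight by $k(n+1)$. The quotient $\BB/\hbar\BB$ is the commutative vertex algebra $(\cB,\partial)$.
\item There is a graded $R$-linear involution $\Theta$ of $\BB$ which reduces to $\theta$ and satisfies
\be
\label{anti}
\Theta(f_{(n)}g)=(-1)^{n+1}(\Theta f)_{(n)}(\Theta g),\qquad n\in\mathbb Z .
\ee
\end{enumerate}
\end{definition}
Condition \eqref{anti} says that $\Theta$ is a symmetry combined with the reflection $z\mapsto-z$. The space $\FF=\BB/\partial\BB$ of quantum local functionals is a Lie algebra for
\be
\qb{\textstyle\int f}{\int g}=\hbar^{-1}\textstyle\int f_{(0)}g .
\ee
It is free over $R$, because $\partial$ is injective on $\cB_+$. Modulo $\hbar$ we get a Poisson bracket on $\cF$, which we say is quantized by $\BB$. If $\qb{\int f}{\int g}=0$, the operators $f_{(0)}=\frac{1}{2\pi i}\oint f(z)dz$ and $g_{(0)}$ commute on every $\BB$-module.

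\begin{theorem}\label{th:main}
Let $\BB$ be any reversible quantization of $(\cB,\partial)$. Let $a\mapsto F_a$ be a homogeneous linear map $\fa\to\cF$ such that, for the bracket quantized by $\BB$,
\[
\{F_a,\cdot\}=\partial_a,\qquad \{F_a,F_b\}=0,\qquad \theta F_a=F_a .
\]
Then it lifts to a homogeneous linear map $a\mapsto\widehat F_a\in\FF$ with $\qb{\widehat F_a}{\widehat F_b}=0$ for all $a,b\in\fa$.
\end{theorem}
\prf
We first show that $\HH^2(\fa,\cF)$ is even. We have $\cF=\CC\oplus\cF_+$ with $\cF_+=\cB_+/\partial\cB_+$, and the claim is clear for $\CC$. The injection $\partial:\cB_+\to\cB_+$ gives exact sequences
\be
\label{les}
\HH^j(\fa,\cB_+)\longrightarrow\HH^j(\fa,\cF_+)\longrightarrow\HH^{j+1}(\fa,\cB_+).
\ee
The first map commutes with $\theta$. The second anticommutes with $\theta$, because $\partial$ does. An odd class in $\HH^2(\fa,\cF_+)$ thus maps to an even class of degree $3$, which is zero by Theorem \ref{th:coh}. So it comes from an odd class in $\HH^2(\fa,\cB_+)$, which is zero by the same theorem.

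Now suppose that we have homogeneous $\Theta$-invariant lifts with
\be
\qb{\widehat F_a}{\widehat F_b}=\hbar^n c(a,b)\mod\hbar^{n+1},\qquad c(a,b)\in\cF .
\ee
For $n=1$, any homogeneous invariant lifts will do. By the Jacobi identity, $c$ is a homogeneous $2$-cocycle. By \eqref{anti}, $\Theta$ reverses the Lie bracket, so $\theta(c(a,b))=-c(a,b)$. Thus $c$ is odd, and by the first part
\[
c(a,b)=\partial_a\eta(b)-\partial_b\eta(a)
\]
for a homogeneous $\eta:\fa\to\cF$. Applying $\theta$ to this equation shows that $\theta\circ\eta$ also solves it. After averaging, $\eta$ has $\theta$-invariant values. Lift them to $\Theta$-invariant elements of $\FF$ and replace $\widehat F_a$ by $\widehat F_a-\hbar^n\eta(a)$. The new lifts commute modulo $\hbar^{n+1}$.

The iteration converges $\hbar$-adically. If $\hbar$ has positive weight, it stops after finitely many steps for each $a$.
\finprf

It remains to construct reversible quantizations. Let $\mathbb S_k$ be the $\beta\gamma$ system generated by the coordinates $v,v',\dots$ of Lemma \ref{l:Darboux}. Let $\mathbb J$ be the universal current algebra, generated by $J^x=(J,x)$, $x\in\g$. They are defined over $\CC[\hbar]$ by
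\be
\label{OPE}
v(z)v'(w)\sim\frac{\hbar\{v,v'\}}{z-w},\qquad
J^x(z)J^y(w)\sim\frac{\hbar\,(x,y)}{(z-w)^2}+\frac{\hbar\,J^{[x,y]}(w)}{z-w}.
\ee
By Proposition \ref{p:second}, $\nu$ is quadratic in the linear coordinates of $\cO_{k-1}$. Put $\widehat I=J_\h+\no{\nu}$. Let $\KK_k$ be the commutant of $\widehat I$ in $\mathbb V=\mathbb S_{k-1}\otimes\mathbb J$, taken over $\CC[[\hbar]]$.

\begin{theorem}\label{th:dual}
Let $\g$ be simple, $A\in\h$ regular and $k\ge1$.
\begin{enumerate}
\item The Hamiltonians $H_a$, $a\in\fa$, of the ultralocal bracket \eqref{Skl} lift to commuting local functionals of $\mathbb S_k$, each polynomial in $\hbar$.
\item The Hamiltonians $G_a$, $a\in\fa$, of the second bracket lift to commuting local functionals of $\KK_k$.
\end{enumerate}
\end{theorem}
\prf
The substitutions $v\mapsto\theta v$ and $J^x\mapsto J^{x^t}$ change the sign of the simple poles in \eqref{OPE} and preserve the double pole. So they extend to involutions $\Theta$ of $\mathbb S_k$ and $\mathbb J$ satisfying \eqref{anti}.

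For 1, give $\hbar$ weight $1$. Since $\{v,v'\}\ne0$ requires the weights of $v$ and $v'$ to add up to $k+1$, the products have the required weights. The charge zero part of $\mathbb S_k$ is then a reversible quantization of the first bracket. Apply Proposition \ref{p:first} and Theorem \ref{th:main}.

For 2, give $J$ weight $k$ and $\hbar$ weight $0$. By Wick's theorem,
\[
\widehat I^h(z)\widehat I^{h'}(w)\sim\hbar\,\frac{(h,h')+O(\hbar)}{(z-w)^2},
\]
with a scalar numerator. The modes $\hbar^{-1}\widehat I_n$ and $\widehat I_{-n}$, $n>0$, therefore generate a Weyl algebra over $\CC[[\hbar]]$, and the former act locally nilpotently. The algebraic Stone--von Neumann theorem gives
\be
\label{SvN}
\mathbb V=\CC[\widehat I_{-1},\widehat I_{-2},\dots]\otimes\mathbb V^{\rm vac},
\ee
where $\mathbb V^{\rm vac}$ is the common kernel of the $\hbar^{-1}\widehat I_n$, $n>0$. Modulo $\hbar$ this is the same decomposition for $\cV$, so $\mathbb V^{\rm vac}/\hbar\mathbb V^{\rm vac}\cong\cV/(I)=\cA$. The commutant $\KK_k$ is the charge zero part of $\mathbb V^{\rm vac}$. It is thus free over $\CC[[\hbar]]$, and it reduces to the Poisson commutant of $I$, which is isomorphic to $\cB$.

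The involution $\theta$ fixes $\nu$, since it reverses both the bracket and the action of $\h$. So $\Theta$ fixes $\widehat I$ and preserves $\KK_k$. Hence $\KK_k$ is a reversible quantization of the second bracket. Apply Propositions \ref{p:first} and \ref{p:second} and Theorem \ref{th:main}.
\finprf

\subsection{Finite level: the conjecture of Feigin and Frenkel}\label{s:FF}

Let $k=1$, so that $V=\lda A-J$ and $\widehat I=J_\h$. Then \eqref{SvN} holds over $\CC[\hbar]$, and we write $\KK$ for the commutant over this ring. It does not depend on $A$. At $\hbar=1/\kappa$ the fields $\kappa J^x$ are Kac--Moody currents of level $\kappa$, and $\KK$ is the universal parafermion algebra. A functional has {\it spin} $n$ if its density has weight $n+1$.

Let $\mathbb M$ be the $\mathbb J$-module induced from the adjoint representation. It is generated by vectors $\Phi_y$, $y\in\g$, to which we give weight $0$, with $J^x_0\Phi_y=\hbar\Phi_{[x,y]}$ and $J^x_n\Phi_y=0$ for $n>0$. If $1+h^\vee\hbar$ is invertible, the Sugawara translation operator acts on $\mathbb M$ by
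\be
\label{Sug}
[L_{-1},J^x_n]=-nJ^x_{n-1},\qquad L_{-1}\Phi_y=\frac{1}{1+h^\vee\hbar}\sum_iJ^{e^i}_{-1}\Phi_{[e_i,y]},
\ee
where $e_i$, $e^i$ are dual bases of $\g$. Let $\WW\subset\mathbb M$ be the common kernel of the $\hbar^{-1}J^h_n$ with $h\in\h$, $n\ge0$. It is stable under $\KK$ and $L_{-1}$. A functional $\int f$ of $\KK$ acts on $\WW$ by $\hbar^{-1}f_{(0)}$, and this action commutes with $L_{-1}$.

\begin{definition}
A functional $\int f$ of $\KK$ is $A$-conserved if $\hbar^{-1}f_{(0)}\Phi_A\in L_{-1}\WW$.
\end{definition}
This is Zamolodchikov's criterion \cite{Za} for conservation under the perturbation by $\Phi_A$, which defines the homogeneous sine-Gordon model \cite{FGHM}.

We first look at $\hbar=0$. As in \eqref{SvN}, $\WW/\hbar\WW=\cB(\g)$. A classical functional $F$ acts on it by $\{F,\cdot\}+{\rm ad}(\delta F/\delta J)$. By \eqref{gradG} and \eqref{Sug}, $G_a$ acts by $\nabla_a$, and $L_{-1}$ acts by $\nabla_s=\partial+{\rm ad}\,J$. The operator $\nabla_s$ is injective on $\cB(\g)$. In weight $0$ it is the map $h\mapsto[J,h]$, and in positive weight it suffices to look at the terms of lowest degree in the fields.

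The next lemma is a form of the classical result of \cite{FF99}.

\begin{lemma}\label{l:ker}
At $\hbar=0$, the $A$-conserved functionals of spin $n\ge1$ are the $G_{h\lda^n}$, $h\in\h$. They form a space of dimension $\ell$.
\end{lemma}
\prf
The $\lda$-derivative of the zero curvature equation at $\lda=0$ reads $\nabla_aA=\nabla_s(\partial_\lda V_a(0))$. So the $G_a$ are $A$-conserved. The map $a\mapsto G_a$ is injective, because $a\mapsto\partial_a|_\cB$ is injective on $\fa$ by \eqref{lin}.

We claim that a homogeneous $A$-conserved $F$ of positive spin with no quadratic part is zero. Otherwise, let $F_d\neq0$ be its part of lowest degree $d\ge3$ in $J=\sum J_\alpha e_\alpha$ and its derivatives. We can write uniquely
\[
F_d=\sum_{\alpha_1,\dots,\alpha_d}\int\sigma_{\alpha_1\dots\alpha_d}(p_1,\dots,p_d)\,J_{\alpha_1}\cdots J_{\alpha_d}.
\]
Here $p_i$ differentiates the $i$-th factor, and the symbol $\sigma$ is a polynomial on the hyperplane $\sum p_i=0$, symmetric in the pairs $(\alpha_i,p_i)$. By assumption
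\[
[\delta F/\delta J,A]=\partial\zeta+[J,\zeta]
\]
with $\zeta$ of positive weight. The lowest part $\zeta_{d-1}$ of $\zeta$ thus satisfies $\partial\zeta_{d-1}=[\delta F_d/\delta J,A]$. Pairing the equation with $A$ and integrating gives $\int([A,J],\zeta_{d-1})=0$. In terms of symbols this is
\[
\sigma_{\alpha_1\dots\alpha_d}\cdot\sum_{i=1}^d\frac{\alpha_i(A)^2}{p_i}=0 .
\]
For $d\ge3$ no two of the $p_i$ are proportional on the hyperplane, so the sum is a nonzero rational function. Hence $\sigma=0$, a contradiction.

Now let $F$ be any $A$-conserved functional of spin $n$. Then $\partial_aF=\{G_a,F\}$ is $A$-conserved too. It has no quadratic part, since the linearized flows \eqref{lin} preserve $\int J_\alpha\partial^jJ_{-\alpha}$. By the claim, $F\in\HH^0(\fa,\cF_+)$. By \eqref{les} and Theorem \ref{th:coh}, the spin $n$ part of this space embeds in $\HH^1(\fa,\cB)_n$, which has dimension $\ell$.
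\finprf

\begin{lemma}\label{l:curve}
Let $\widehat G_a$ be commuting homogeneous lifts of the $G_a$ over $\CC[[\hbar]]$. There is a series $A(\hbar)\in A+\hbar\,\h[[\hbar]]$ such that all $\widehat G_a$ are $A(\hbar)$-conserved.
\end{lemma}
\prf
Since $\nabla_s$ is injective, $\WW/L_{-1}\WW$ is free over $\CC[[\hbar]]$ and reduces to $\cY=\cB(\g)/\nabla_s\cB(\g)$. The lifts define an action of $\fa$ on it. Suppose that $\widehat G_a\cdot\Phi_{A(\hbar)}=\hbar^ne(a)$ modulo $\hbar^{n+1}$, which is true for $n=1$ and $A(\hbar)=A$. Then $e$ is a $1$-cocycle of weight $0$ with values in $\cY$. In the exact sequence
\[
\HH^1(\fa,\cB(\g))_0\longrightarrow\HH^1(\fa,\cY)_0\longrightarrow\HH^2(\fa,\cB(\g))_{-1}
\]
the outer terms vanish by Theorem \ref{th:coh}. So $e(a)=\nabla_ah$ with $h\in\cY_0=\h$. Replace $A(\hbar)$ by $A(\hbar)-\hbar^nh$ and iterate.
\finprf

\begin{theorem}\label{th:FF}
Let $\g$ be simple and $A\in\h$ regular. There are local functionals $\widehat G_a$ of $\KK$, linear in $a\in\fa$ and polynomial in $\hbar$, with $\widehat G_{h\lda^n}$ of spin $n$, such that:
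\begin{enumerate}
\item They commute, and at $\hbar=0$ they are the Hamiltonians $G_a$ of the $\g$-AKNS hierarchy.
\item At every level $\kappa=1/\hbar\in\CC\setminus\{0\}$, they span a space of dimension $\ell$ in each positive spin.
\item They are $A$-conserved for every real $\kappa>0$. For each $n$ and all but finitely many $\kappa\in\CC$, the $\widehat G_{h\lda^n}$ are exactly the $A$-conserved functionals of spin $n$.
\end{enumerate}
\end{theorem}
\prf
Let $\FF_n$ be the $\CC[\hbar]$-module of functionals of spin $n\ge1$. It is free of finite rank. Indeed $\partial$ is injective in positive weight at each value of $\hbar$, as one sees on the terms of highest degree in the currents.

Let $C_n$ be the set of $\hbar\ne-1/h^\vee$ at which $L_{-1}$ is injective on $\WW_{n-1}$. It is Zariski open and contains $0$. It also contains all $\hbar>0$. For these values the eigenvalues of $L_0$ on $\mathbb M$ are positive, whereas a vector killed by $L_{-1}$ would generate a finite-dimensional module over $L_{-1},L_0,L_1$, on which $L_0$ has trace zero.

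We now let $A$ vary. Over $\h_{\rm reg}\times C_n$ we have an algebraic map of vector bundles
\be
S_n:\FF_n\longrightarrow\WW_n/L_{-1}\WW_{n-1},\qquad \textstyle\int f\longmapsto\hbar^{-1}f_{(0)}\Phi_A .
\ee
By Lemma \ref{l:ker}, its kernel has dimension $\ell$ at each point $(A,0)$. By Theorem \ref{th:dual} and Lemma \ref{l:curve}, through each such point passes a formal curve $(A(\hbar),\hbar)$, independent of $n$. Along it, each $\ker S_n$ contains $\ell$ sections that are independent modulo $\hbar$, and all these sections commute.

These curves are Zariski dense. Indeed, let $\varphi\ne0$ be regular near $(A,0)$ and vanish on all the curves through nearby points. Write $\varphi=\hbar^m\varphi_1$, where $\varphi_1$ is not identically zero on $\hbar=0$. Then $\varphi_1$ vanishes on the curves as well, hence at their base points, a contradiction.

Applied to the minors of $S_n$, this shows that $\dim\ker S_n\ge\ell$ everywhere. So $\ker S_n$ is a vector bundle of rank $\ell$ on a Zariski neighbourhood of $\h_{\rm reg}\times\{0\}$. Along each curve it is spanned by the commuting sections above. The bracket of local sections of $\ker S_n$ and $\ker S_{n'}$ thus vanishes on all the curves, and so it vanishes identically.

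Finally, fix $A$. The elements of $\FF_n$ killed by $S_n$ over $\CC(\hbar)$ form a saturated submodule of rank $\ell$, hence a free direct summand of $\FF_n$. These summands commute with each other. The fibre of the $n$-th summand lies in $\ker S_n$ at every point of $C_n$. It equals $\ker S_n$ at $0$ and at all but finitely many other points. Choose a basis of each summand reducing to $G_{h_i\lda^n}$, where $h_i$ is a basis of $\h$, and extend linearly.
\finprf

\noindent{\bf Remark:} Statements 1 and 2 are the conjecture of Feigin and Frenkel in the form given in \cite{FF07}. We do not use the Wakimoto realization in which \cite{FF99} is written. The charges also commute on integrable modules of positive integer level, but there they need not stay linearly independent.

\section{Examples}\label{s:ex}

For $\g={\rm sl}(2,\CC)$ we take $A=\sigma_3/2$. The upper right and lower left entries of $Q_A$ are written $\sum q_j\lda^{-j}$ and $-\sum r_j\lda^{-j}$, and $P_n=-H_{A\lda^n}$. A prime denotes $\partial$. All products of $\beta\gamma$ fields are Wick ordered.

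\subsection{Known cases: NLS and the quadratic Hamiltonians}

For $k=1$ the first bracket is quantized by $q(z)r(w)\sim\hbar/(z-w)$, with $q=q_1$ and $r=r_1$. The nonlinear Schr\"odinger (NLS) and modified KdV Hamiltonians are
\be
P_2=\int(q''r+q^2r^2),\qquad P_3=\int(q'''r+3qq'r^2).
\ee
The double contractions give $\qb{P_2}{P_3}=12\hbar\int(q^2r'^2-q'^2r^2)$. This is odd under the reversal, as in the proof of Theorem \ref{th:main}. It is cancelled by taking
\be
\widehat P_3=P_3+6\hbar\int q^2r^2 .
\ee

For the second bracket and any $\g$, normalize $(e_\alpha,e_{-\alpha})=1$. The charges of spin $1$ are
\be
\widehat G_{h\lda}=\sum_{\alpha>0}\frac{\alpha(h)}{\alpha(A)}\int\Big(\no{J_\alpha J_{-\alpha}}-\frac\hbar2\,\no{\alpha(J_\h)^2}\Big).
\ee
Indeed the density lies in $\KK$ once its first term is symmetrized, and this functional sends $\Phi_A$ to $(1+h^\vee\hbar)L_{-1}\Phi_h$. We recover the densities of weight $2$ of \cite{FGHM}.

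\subsection{A new case: dual NLS and the Gerdjikov--Ivanov flow}

For $k=2$ there are four fields. The nonzero contractions are
\be
q_1(z)r_2(w)\sim q_2(z)r_1(w)\sim\frac{\hbar}{z-w}.
\ee
The flow $t_1$ is NLS with space and time exchanged. The flow $t_4$ reduces to the Gerdjikov--Ivanov system at $q_2=r_2=0$ \cite{AC}. Their Hamiltonians are
\begin{align}
P_1&=\int\big(q_2r_2+q_1'r_1-q_1^2r_1^2\big),\\
P_4&=\int\Big(q_1''r_2+q_2r_1''+2(q_2r_1^2q_1'-r_2q_1^2r_1')+2(q_1r_2+q_2r_1)(q_2r_2-q_1^2r_1^2)\Big).
\end{align}
Single contractions cancel by classical involution, and triple contractions give a total derivative. The double contractions of $-q_1^2r_1^2$ with $2(q_1r_2+q_2r_1)q_2r_2$ leave
\be
\qb{P_1}{P_4}=8\hbar\int\Big(q_2(q_1r_1r_1'+2q_1'r_1^2)+r_2(q_1q_1'r_1+2q_1^2r_1')\Big).
\ee
The corrected Hamiltonian
\be
\widehat P_4=P_4+\hbar\int\big(12q_1q_1'r_1^2-8q_2'r_2-8q_1''r_1\big)
\ee
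commutes exactly with $P_1$, since only single contractions contribute to the bracket of $P_1$ with the new term.

\section{Discussion and conclusion}

\subsection{A common origin for quantum integrability}

In \cite{AC}, the $r$-matrix shared by the dual formulations was traced back to the FNR phase space. Their quantum integrability has the same source. A choice of space variable only selects the quotient $\cF$ of $\cB$, and the sequence \eqref{les} sends the anomaly back to a group in which all times play the same role. This is why Theorem \ref{th:main} needs no information on the Poisson bracket, and applies to the ultralocal and non-ultralocal structures alike.

The lifts in Theorem \ref{th:main} are not unique. Up to conjugation, the freedom at each order lies in $\HH^1(\fa,\cF)$, which by \eqref{les} is controlled by $X^1$ and $X^2$. The proof of Theorem \ref{th:coh} gives $X^1=\ft^\vee$ and $X^2=Y^2/\CC\omega$. So this freedom is linear or bilinear in the times and the conservation laws, in agreement with the deformations of Smirnov and Zamolodchikov \cite{SZ}.

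\subsection{Outlook}

We have proved that each dual quantum theory has a full set of commuting local charges. We have not proved that the theories for different $k$ are equivalent. A first step would be to compare the spaces $\mathbb S_k$ as modules over the quantum flows. For the second bracket and $k\ge2$, our Hamiltonians are only formal series in $\hbar$. We also say nothing about the spectra, for which \cite{FF07} predicts a description by affine opers. Finally, our proof uses the grading of the rational hierarchy, so trigonometric and elliptic $r$-matrices require a further argument.

\end{document}
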